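# Global regularity for helical Navier–Stokes flows with energy-supercritical dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that large helically symmetric solutions, with swirl, of the three-dimensional Navier–Stokes equations with dissipation $(-\Delta)^s$ are globally smooth for every $s\in(1/3,1)$. In this symmetry class the energy is critical at $s=1$, the case settled by Mahalov, Titi and Leibovich. The same method proves global regularity for the two-dimensional fractional Boussinesq system in the whole subcritical range.

## 1. Introduction

Let $\Lambda=(-\Delta)^{1/2}$ and $\mathcal D=\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)$. Consider
$$\partial_tu+u\cdot\nabla u+\nabla\Pi+\nu\Lambda^\alpha u=0,\qquad \operatorname{div}u=0\quad\text{in }\mathcal D. \tag{NS}$$
A field is *helical* if $u(R_\sigma x+\sigma e_3)=R_\sigma u(x)$ for all $\sigma$, where $R_\sigma$ is the rotation by $\sigma$ about the $x_3$-axis. Other pitches reduce to this one by scaling. The symmetry is generated by $\xi=(-x_2,x_1,1)$, and $\eta=\xi\cdot u$ is the *helical swirl*.

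**Previous results.** Without symmetry, large-data global regularity holds for $\alpha\ge5/2$ (Lions [L]). For helical flows it holds at $\alpha=2$, by Mahalov, Titi and Leibovich [MTL]. Their theorem has been extended to the whole space [JLNN], to horizontal viscosity [LN], and to $L^1$ vorticity [GH].

All of these helical results use second-order dissipation. The energy of a helical flow scales like a two-dimensional $L^2$ norm, which is supercritical once $\alpha<2$. For the Euler equations, global regularity is known when $\eta=0$ [D, ET] and is open with swirl (see [DLN]). Dissipation does not preserve the condition $\eta=0$. I know of no global regularity theorem for general large helical data for any $0<\alpha<2$.

**Theorem 1.** *Let $2/3<\alpha<2$ and $\nu>0$. Let $u_0\in\bigcap_kH^k(\mathcal D)$ be helical and divergence free, with $\xi\cdot u_0\in L^\infty$. Then (NS) has a unique solution with datum $u_0$ that belongs to $C([0,\infty);H^k(\mathcal D))$ for every $k$.*

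There is no smallness assumption. Every smooth, compactly supported, divergence-free helical field is admissible.

The method also applies to the Boussinesq system on $\mathbb R^2$:
$$\partial_tu+u\cdot\nabla u+\nabla\Pi+\nu\Lambda^\alpha u=\theta e_2,\quad \partial_t\theta+u\cdot\nabla\theta+\kappa\Lambda^\beta\theta=0,\quad \operatorname{div}u=0. \tag{B}$$

**Theorem 2.** *Let $\alpha,\beta\in(0,1)$ with $\alpha+\beta>1$, and let $\nu,\kappa>0$. For all data in $H^\sigma(\mathbb R^2)$, $\sigma>2$, with $\operatorname{div}u_0=0$, system (B) has a unique solution in $C([0,\infty);H^\sigma)$.*

Ye [Y] treated part of this range, with $\alpha>(10-2\sqrt{10})/5$. Stefanov, Wu, Xu and Ye covered all $\alpha>2/3$ in [SWXY1]. For $\alpha\le2/3$, their best result [SWXY2] requires
$$\beta\ge\tfrac{4-2\alpha}{4+\alpha}\ \text{ if }\alpha\le\sqrt{13}-3,\qquad \beta>\max\big\{\tfrac{4-6\alpha}{\alpha},\tfrac{2-\alpha-2\alpha^2}{2\alpha}\big\}\ \text{ otherwise}.$$
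Both [SWXY2] and [LWXY] list the subcritical case with $\alpha,\beta$ near $1/2$ as open.

I do not claim that $2/3$ is sharp in Theorem 1. I also do not treat the line $\alpha+\beta=1$, where regularity is known for $\alpha>(\sqrt{57}-5)/4$ [LWXY].

**Method.** The scheme resembles that of Ye's paper [Y], which builds on Hmidi, Keraani and Rousset [HKR]. One replaces the vorticity by a combined quantity that cancels the worst forcing term, at the price of commutators. One then uses the dissipation of a transported scalar, together with a dyadic smoothing estimate adapted from [Y], to control what remains. For helical flows the scalar is $\eta$, and the combined quantity is
$$\zeta=\omega_3-\frac{x_1\partial_1\eta+x_2\partial_2\eta}{|\xi|^2}=\frac{\xi\cdot\omega}{|\xi|^2},\qquad \omega=\operatorname{curl}u .$$

The new ingredient is to measure dissipation against the solution $p$ of the adjoint equation. The entropy of $p$ gives $\alpha/2$ derivatives on $\sqrt p$, with only logarithmic dependence on the drift. The bounded scalar gives another $\alpha/2$ derivatives in $L^2(p\,dx\,dt)$. Together they make the forcing of $\zeta$ sublinear in the velocity gradient.

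The entropy and moment argument goes back to Nash [N]. Related uses of adjoint equations appear in [KN, E]. The pointwise use of dissipation follows [CC, CV].

## 2. Linear estimates

### Conventions

In both proofs we assume that the maximal time $T^*$ of a smooth solution is finite. Fix $T<T^*$, and let $Q$ be $3$ plus the supremum over $[0,T]$ of the $H^6$ norm of the solution.

Constants may depend on the data, the parameters and $T^*$, but not on $T$. We write $X\lesssim Y$ for $X\le CY$, and
$$X\lessapprox Y\quad\text{for}\quad X\le C(\log Q)^CY .$$
It suffices to prove $Q\lessapprox1$. Then $Q$ is bounded independently of $T$, and standard local theory continues the solution past $T^*$.

The norm $\|\cdot\|_\infty$ is taken over space and $t\in[0,T]$. We work on $\mathbb R^d$, $d\in\{2,3\}$, and regard functions on $\mathcal D$ as periodic functions on $\mathbb R^3$.

The letters $K,L,N$ range over $1,2,4,\dots$. Fix a smooth radial $\chi$ equal to $1$ on $B_1$ and supported in $B_2$. Put $P_{\le K}=\chi(D/K)$, $P_1=P_{\le1}$, $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$, and $f_K=P_Kf$. For a kernel $\psi$, write $\psi^K=K^d\psi(K\cdot)$. Call $\psi$ *annular* if $\hat\psi\in C_c^\infty(\mathbb R^d\setminus\{0\})$.

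For $0<\gamma<2$, define
$$\Gamma_\gamma f(x)=c_{d,\gamma}\int\frac{|f(x+y)-f(x)|^2}{|y|^{d+\gamma}}\,dy,\qquad O_Kf(x)=\int\frac{K^d|f(x+y)-f(x)|}{(1+K|y|)^{10}}\,dy .$$
The constant is chosen so that $2f\Lambda^\gamma f=\Lambda^\gamma(f^2)+\Gamma_\gamma f$.

If $\psi$ is Schwartz with mean zero, then $\psi^K*f(z)=\int\psi^K(z-y)(f(y)-f(x))\,dy$ for every $x$. Estimating directly, or by Cauchy–Schwarz, gives
$$\begin{aligned}|\psi^K*f(z)|&\lesssim(1+K|z-x|)^{10}\,O_Kf(x),\\ |\psi^K*f(z)|&\lesssim(1+K|z-x|)^{5/2}K^{-\gamma/2}(\Gamma_\gamma f(x))^{1/2}.\end{aligned} \tag{1}$$

**Lemma 3.** *For bounded smooth $f,g$, the following hold pointwise.*

*(a) $O_K(fg)\le\|f\|_\infty O_Kg+\|g\|_\infty O_Kf$, and*
$$O_Kf\lesssim\min\{\|f\|_\infty,\ K^{-1}\|\nabla f\|_\infty,\ K^{-\gamma/2}(\Gamma_\gamma f)^{1/2}\}.$$

*(b) $|f_L|^2\lesssim L^{-\gamma}\Gamma_\gamma f_L$ for $L\ge2$, and $|\nabla f|^2\lesssim K^{-\gamma}\Gamma_\gamma\nabla f+K^2(O_Kf)^2$.*

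*(c) For $K\ge N$,*
$$K^{\gamma/2}O_Kf\lesssim(N/K)^{1-\gamma/2}(\Gamma_\gamma f)^{1/2}+\sum_{L>N}\min\{1,L/K\}^{1-\gamma/2}(\Gamma_\gamma f_L)^{1/2}.$$

*Proof.* Part (a) follows from the definitions and Cauchy–Schwarz.

For (b), the multiplier $\chi(8D/L)$ annihilates $f_L$ and its kernel has integral one, so $|f_L|\lesssim O_Lf_L$. Also
$$|\nabla f|\le|\nabla f-P_{\le K}\nabla f|+|\nabla P_{\le K}f|\lesssim O_K\nabla f+KO_Kf.$$
Now use (a).

For (c), apply the second bound in (1) to $\nabla P_{\le L}f$ and integrate along segments. For $L\le K$ this gives
$$O_KP_{\le L}f\lesssim K^{-1}L^{1-\gamma/2}(\Gamma_\gamma f)^{1/2}.$$
Use this for $P_{\le N}f$, and for $f_L=P_{\le2L}f_L$ when $N<L<K$. Use (a) for the remaining blocks. ∎

Let $b$ be divergence free and bounded together with all its space derivatives. Put $D_t=\partial_t+b\cdot\nabla$. If $\psi^L$ is the kernel of $P_L$, then
$$r_L:=b\cdot\nabla f_L-P_L(b\cdot\nabla f)=\int\nabla\psi^L(x-y)\cdot(b(x)-b(y))\,(f(y)-f(x))\,dy. \tag{2}$$
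In particular, $|r_L|\lesssim\|\nabla b\|_\infty O_Lf$.

**Lemma 4 (smoothing).** *Suppose $(D_t+\kappa\Lambda^\gamma)f=g$, where $f,g$ are bounded together with all their space derivatives. Then, for $L\ge2$,*
$$(D_t+\kappa\Lambda^\gamma)(f_L^2)+\tfrac\kappa2\Gamma_\gamma f_L\le CL^{-\gamma}|g_L+r_L|^2, \tag{3}$$
$$\|f_L\|_\infty\lesssim\|f_L(0)\|_\infty+L^{-\gamma}\|g_L+r_L\|_\infty. \tag{4}$$
*Moreover, with $S=1+\|\nabla b\|_\infty$,*
$$\|\nabla f\|_\infty\lesssim\|\nabla f(0)\|_\infty+S^{1/\gamma}\|f\|_\infty+\|\nabla g\|_\infty. \tag{5}$$

*Proof.* We have $(D_t+\kappa\Lambda^\gamma)(f_L^2)+\kappa\Gamma_\gamma f_L=2f_L(g_L+r_L)$. Lemma 3(b) and Young's inequality give (3). Lemma 3(b) and the maximum principle then give (4).

Similarly,
$$(D_t+\kappa\Lambda^\gamma)|\nabla f|^2+\kappa\Gamma_\gamma\nabla f\le3S|\nabla f|^2+|\nabla g|^2.$$
Take $K^\gamma$ comparable to a large multiple of $S$ in Lemma 3(b). This gives $\kappa\Gamma_\gamma\nabla f\ge4S|\nabla f|^2-CS^{1+2/\gamma}\|f\|_\infty^2$. The maximum principle yields (5). ∎

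### The adjoint density

Let $\mathcal L=D_t+\nu\Lambda^\alpha$. Fix an even probability density $\phi$ that is the square of a function in $C_c^\infty(B_1)$. Given $t_0\le T$, $x_0\in\mathbb R^d$ and $M\ge1$, solve
$$-D_tp+\nu\Lambda^\alpha p=0\ \text{ on }[0,t_0],\qquad p(t_0)=\phi^M(\cdot-x_0).$$
The solution is a smooth probability density with integrable derivatives, and $p\le CM^d$.

For $0<\mu<\min\{1,\alpha\}$, both $\nabla$ and $\Lambda^\alpha$ of $(1+|x-x_0|^2)^{\mu/2}$ are bounded. Testing with truncations of this weight gives
$$\int p(t,x)(1+|x-x_0|)^\mu\,dx\lesssim1+\|b\|_\infty. \tag{6}$$
Write
$$\langle f\rangle=\int_0^{t_0}\!\!\int pf\,dx\,dt,\qquad \|f\|_*=\langle|f|^2\rangle^{1/2}.$$
Integration by parts gives
$$(\phi^M*f)(t_0,x_0)=\int p(0)f(0)\,dx+\langle\mathcal Lf\rangle. \tag{7}$$
By (6), cutoffs and dominated convergence, (7) holds whenever $f,\partial_tf,\nabla f,\nabla^2f$ are $O((1+|x|)^\mu)$. All estimates below are uniform in $(t_0,x_0)$.

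**Lemma 5.** *Assume $M+\|b\|_\infty\lesssim Q^C$. Then $I(t)=\int\Gamma_\alpha\sqrt p\,dx$ satisfies*
$$\int_0^{t_0}I\,dt\lesssim\log Q. \tag{8}$$
*For annular $\psi$, bounded smooth $f,g$, and $K\ge2$,*
$$|\langle\psi^K*f\rangle|\lessapprox K^{-\alpha/2}\|O_Kf\|_*, \tag{9}$$
$$|\langle gf_K\rangle|\lessapprox K^{-\alpha/2}\big(\|g\|_\infty+\langle\Gamma_\alpha g\rangle^{1/2}\big)\|f_K\|_{L^2_tL^\infty_x}. \tag{10}$$

*Proof.* For $0<\varepsilon<1$, let $\Psi(p)=(p+\varepsilon)\log(p+\varepsilon)-\varepsilon\log\varepsilon$. Then $p\log p\le\Psi(p)\le p\log(1+p)+p$. Since $b$ is divergence free and $(s-s')(\log s-\log s')\ge4(\sqrt s-\sqrt{s'})^2$,
$$\frac d{dt}\int\Psi(p)\,dx\ge2\nu\int\Gamma_\alpha\sqrt{p+\varepsilon}\,dx.$$
At time $t_0$ we have $\int\Psi(p)\lesssim\log Q$. At time $0$, put $q=(1+|x-x_0|)^{-d-1}$. Jensen's inequality and (6) give
$$-\int p\log p\le\log\int q+\frac{d+1}\mu\log\int p\,(1+|x-x_0|)^\mu\lesssim\log Q.$$
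Letting $\varepsilon\to0$ and using Fatou's lemma proves (8).

Let $k\ge0$ be even and rapidly decreasing, and let $G\ge0$. Factor $p(x)-p(y)$ as a difference of squares and apply Cauchy–Schwarz. Since $k^K(y)\lesssim K^{-\alpha}|y|^{-d-\alpha}$, we obtain
$$\iint k^K(x-y)\,|p(x)-p(y)|\min\{G(x),G(y)\}\,dx\,dy\lesssim K^{-\alpha/2}I^{1/2}\Big(\int pG^2\Big)^{1/2}. \tag{11}$$

To prove (9), choose an even annular $\tilde\psi$ with $\tilde\psi*\psi=\psi$. Then
$$\int p\,(\psi^K*f)=\iint\tilde\psi^K(x-y)\,(p(y)-p(x))\,(\psi^K*f)(x)\,dx\,dy.$$
By (1), $|\psi^K*f(x)|\lesssim(1+K|x-y|)^{10}\min\{O_Kf(x),O_Kf(y)\}$. Apply (11), integrate in time, and use (8).

To prove (10), choose $\tilde\psi$ so that $f_K=\tilde\psi^K*f_K$. Then $|\int pgf_K|\le\|f_K\|_{L^\infty_x}\|\tilde\psi^K*(pg)\|_{L^1}$. Also
$$|(pg)(y)-(pg)(x)|\le\|g\|_\infty|p(y)-p(x)|+p(x)|g(y)-g(x)|.$$
Hence (11) with $G=1$ gives
$$\|\tilde\psi^K*(pg)\|_{L^1}\lesssim\|g\|_\infty K^{-\alpha/2}I^{1/2}+\int p\,O_Kg.$$
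Conclude with Lemma 3(a), (8), and Cauchy–Schwarz in time. ∎

Finally, let $X$ be a vector field on $\mathcal D$ or $\mathbb R^2$ with $\|X\|_{L^2}\lesssim1$ and $\|X\|_{H^6}\lesssim Q$. Summing the blocks $K\le Q$ and $K>Q$ separately gives the usual logarithmic estimate
$$\|\nabla X\|_\infty\lessapprox1+\|\operatorname{div}X\|_\infty+\|\operatorname{curl}X\|_\infty. \tag{12}$$

## 3. Proof of Theorem 1

Rescale time and amplitude so that $\nu=1$. The local solution is helical by uniqueness, and the energy identity gives
$$\|u\|_{L^\infty_tL^2}+\|\Lambda^{\alpha/2}u\|_{L^2_tL^2}\lesssim1.$$

### 3.1. Helical structure

Set
$$\rho=|\xi|,\qquad h=\rho^{-2},\qquad e=\xi/\rho,\qquad m=h\xi,$$
$$\theta=\eta/\rho,\qquad v=u-\eta m,\qquad V=v/\rho,\qquad W=u/\rho=V+\theta m,\qquad \zeta=m\cdot\omega .$$
The splitting of $u$ along and across $\xi$ is also used in [JLNN].

Helical symmetry implies $\xi\cdot\nabla u=u\cdot\nabla\xi=e_3\times u$. Since $\operatorname{curl}\xi=2e_3$, it follows that $\nabla\eta=\xi\times\omega$. A direct computation gives $\operatorname{curl}m=2h^2\xi$ and $\operatorname{div}m=0$. Therefore
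$$\omega=\zeta\xi+\nabla\eta\times m,\qquad \operatorname{div}v=0,\qquad \operatorname{curl}v=(\zeta-2h^2\eta)\,\xi. \tag{13}$$
The scalars $\Pi,\rho,\eta,\theta,\zeta$ are constant along $\xi$, so $u\cdot\nabla$ and $v\cdot\nabla$ agree on them. **We use Section 2 with $b=v$.**

The symmetry has three further consequences.

1. For a helical field $X$, the norm $\|X(\cdot,x_3)\|_{L^2(\mathbb R^2)}$ does not depend on $x_3$. Since $\|\psi^K\|_{L^1_{x_3}L^2_{x_1,x_2}}=CK$, we get $\|u_K\|_{L^\infty_x}\lesssim K\|u_K\|_{L^2(\mathcal D)}$.

2. Interpolation on horizontal planes gives $\|X\|_{L^\infty_x}\lesssim\|X\|_{L^2(\mathcal D)}^{1/2}\|\nabla X\|_{L^\infty_x}^{1/2}$.

3. The orbit through $x$ contains the centres of $\gtrsim\rho(x)$ disjoint unit balls in $\mathcal D$. By Sobolev embedding, $u$ and its derivatives are $O(\rho^{-1/2})$ on $[0,T]$. So $\eta$ and its derivatives are $O(\rho^{1/2})$. We use this only qualitatively, to justify (7) with $\mu=1/2$.

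**The swirl equations.** Take the scalar product of (NS) with $\xi$, and use $[\Lambda^\alpha,x_j]=-\alpha\Lambda^{\alpha-2}\partial_j$. This gives
$$\mathcal L\eta=F:=-\alpha\Lambda^{\alpha-2}\omega_3. \tag{14}$$
Using $e$ in place of $\xi$ gives
$$\mathcal L\theta=g:=-\theta\,V\cdot\nabla\rho+[\Lambda^\alpha,e]\cdot u, \tag{15}$$
where $[\Lambda^\alpha,a]\cdot u=\Lambda^\alpha(a\cdot u)-a\cdot\Lambda^\alpha u$.

**The equation for the combined quantity.** The vorticity equation gives
$$\begin{aligned}D_t\zeta+m\cdot\Lambda^\alpha\omega&=m\cdot(\omega\cdot\nabla u)+\omega\cdot(u\cdot\nabla m)\\&=\omega\cdot\nabla(h\eta)+(u\times\omega)\cdot\operatorname{curl}m\\&=\tfrac12(m\times\nabla h)\cdot\nabla(\eta^2)-2h^2v\cdot\nabla\eta.\end{aligned}$$
The last line uses (13), $\omega\cdot\nabla\eta=0$, and $\omega\times\xi=-\nabla\eta$. No product of two velocity gradients remains.

For $j=0,1$ the field $\rho^jm\times\nabla h$ is divergence free. Hence
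$$\mathcal L(\rho^j\zeta)=\operatorname{div}\Phi_j+[\Lambda^\alpha,\rho^jm]\cdot\omega+2(j-4)\rho^{j-3}\theta\,V\cdot\nabla\rho+j\,\zeta\,v\cdot\nabla\rho, \tag{16}$$
where
$$\Phi_j=\tfrac12\rho^j(\xi\times\nabla h)\,\theta^2-2\rho^{j-2}\,\theta V.$$
The coefficients of $\theta^2$ and $\theta V$ in $\Phi_j$ are bounded together with all their derivatives.

**The commutators.** For $a\in\{m,e\}$ and $0<\gamma<1$, we claim that
$$\|P_K([\Lambda^\alpha,a]\cdot u)\|_\infty\lesssim1+K^{\alpha-1}\|W\|_\infty, \tag{17}$$
$$[\Lambda^\alpha,a]\cdot\omega=T_aW+O(1),\qquad \|P_KT_aW\|_\infty\lesssim K^{\alpha-\gamma}\|W\|_{C^\gamma}. \tag{18}$$
Here $T_a$ is a linear operator, $O(1)$ is meant in $L^\infty$, and Hölder norms include the supremum in time.

To see this, split $\Lambda^\alpha=P_1\Lambda^\alpha+A$. The first operator maps $H^{-1}(\mathcal D)$ to $L^\infty$, so it contributes $O(1)$ by the energy bound. The operator $A$ has symbol in $S^\alpha_{1,0}$, and
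$$[A,a]\,\rho=[A,\rho a]-a[A,\rho].$$
The functions $a$, $\nabla(\rho a)$ and $\nabla\rho$ are bounded together with all their derivatives. Thus $[A,a]\rho\in\mathrm{OP}S^{\alpha-1}_{1,0}$. Now substitute $u=\rho W$ and $\omega=\rho(\operatorname{curl}W+\rho^{-1}\nabla\rho\times W)$. Operators in $\mathrm{OP}S^n_{1,0}$ map $B^s_{\infty,\infty}$ to $B^{s-n}_{\infty,\infty}$ for all real $s$ [T, Ch. 13, §8]. This proves (17) and (18).

### 3.2. The a priori estimate

**Step 1. The swirl and its dissipation satisfy**
$$\|\eta\|_\infty+\langle\Gamma_\alpha\eta\rangle+\langle\Gamma_\alpha\theta\rangle\lessapprox1. \tag{19}$$

The symbol $|k|^{\alpha-1}$ is locally square integrable on $\mathbb R^2\times\mathbb Z$, so $\|F_1\|_\infty\lesssim1$. For $K\ge2$, consequence 1 gives $\|F_K\|_{L^\infty_x}\lesssim K^\alpha\|u_K\|_{L^2}$. Hence $\|\nabla F\|_\infty\lesssim Q$, and
$$\sum_{K\ge2}K^{-\alpha/2}\|F_K\|_{L^2_tL^\infty_x}\lesssim\sum_{K\ge2}K^{\alpha/2}\|u_K\|_{L^2_tL^2}\lesssim\sum_K\min\{1,Q/K\}\lesssim\log Q. \tag{20}$$

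Let $\tilde\eta$ be the bounded smooth solution of $\mathcal L\tilde\eta=F$ with $\tilde\eta(0)=0$. Applying (7) to $\eta-\tilde\eta$ and letting $M\to\infty$ gives $\|\eta-\tilde\eta\|_\infty\le\|\eta(0)\|_\infty$.

By (5), $\|\nabla\tilde\eta\|_\infty\lesssim Q^{1/\alpha}\|\tilde\eta\|_\infty+Q$. From now on take $M=C_1Q^2$, with $C_1$ so large that
$$\|\tilde\eta-\phi^M*\tilde\eta\|_\infty\le\tfrac12\|\tilde\eta\|_\infty+1.$$
By (7), (10) and (20), $\|\phi^M*\tilde\eta\|_\infty\lessapprox1$. Therefore $\|\eta\|_\infty\lessapprox1$.

Since $\eta$ is bounded and $\nabla^2\eta=O(\rho^{1/2})$, interpolation gives $|\nabla\eta|^2=O(\rho^{1/2})$. So (7) applies to $\eta^2$, which satisfies $\mathcal L(\eta^2)+\Gamma_\alpha\eta=2\eta F$. By (10) and (20),
$$\langle\Gamma_\alpha\eta\rangle\le\|\eta(0)\|_\infty^2+2\langle\eta F\rangle\lessapprox1+\langle\Gamma_\alpha\eta\rangle^{1/2}.$$
The left side is finite, so it is $\lessapprox1$. Finally, $\Gamma_\alpha\theta\lesssim\Gamma_\alpha\eta+\|\eta\|_\infty^2$. This proves (19).

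**Step 2. Hölder bounds.** The quantity to be controlled is
$$Z=1+\|\nabla V\|_\infty\lesssim Q.$$
Below, $\delta>0$ denotes a constant depending only on $\alpha$, which may decrease from line to line.

By consequence 2 and (19), $\|V\|_\infty+\|W\|_\infty\lessapprox Z^{1/2}$. Also $|\nabla v|\lesssim Z\rho$. Since $\rho$ is $1$-Lipschitz,
$$|v(x)-v(y)|\lesssim Z\rho(x)\,|x-y|\,(1+|x-y|),$$
$$\rho(x)\,|\theta(y)-\theta(x)|\le|\eta(y)-\eta(x)|+\|\eta\|_\infty|x-y|.$$
Insert these into (2) with $f=\theta$, and insert (17) into (15). We obtain
$$|r_L|\lessapprox Z\,(O_L\eta+L^{-1}),\qquad \|g_L\|_\infty\lessapprox Z^{1/2}(1+L^{\alpha-1}). \tag{21}$$
Then (4) and (19) give $\|\theta_L\|_\infty\lessapprox\min\{1,\ ZL^{-\alpha}+Z^{1/2}L^{-1}\}$.

Fix $\gamma$ with $\max\{1/2,\alpha/2\}<\gamma<\min\{1,\alpha\}$. The last bound, and interpolation for $V$, give
$$\|\theta\|_{C^\gamma}\lessapprox Z^{\gamma/\alpha},\qquad \|W\|_{C^\gamma}\lessapprox Z^{\gamma/\alpha}+Z^{(1+\gamma)/2}\lesssim Z^{1-\delta}. \tag{22}$$

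**Step 3. Weighted smoothing.** We show that
$$\sum_KK^{1-\alpha/2}\|O_K\theta\|_*\lessapprox Z^{\max\{0,\,1/\alpha-1\}}. \tag{23}$$
By Lemma 3(a) and (19), $\|O_K\theta\|_*\lessapprox K^{-\alpha/2}$. This proves (23) when $\alpha>1$.

Suppose $\alpha\le1$, and choose $N$ comparable to $Z^{1/\alpha}$. By (19) and (21), $\|r_L\|_*\lessapprox ZL^{-\alpha/2}$ and $\|g_L\|_*\lessapprox Z^{1/2}$. Apply (7) to $\theta_L^2$ and use (3). For $L>N$ this gives
$$\langle\Gamma_\alpha\theta_L\rangle\lessapprox L^{-2}+ZL^{-\alpha}+Z^2L^{-2\alpha}\lesssim(N/L)^\alpha.$$
Both $\alpha/2$ and $1-\alpha/2$ exceed $1/3$. So Lemma 3(c) yields
$$\|O_K\theta\|_*\lessapprox K^{-\alpha/2}\min\{1,N/K\}^{1/3}.$$
Since $1-\alpha<1/3$, the sum in (23) is $\lessapprox N^{1-\alpha}$, as required.

**Step 4. The combined quantity is sublinear in $Z$.** By Lemma 3(a),
$$O_K\Phi_j\lessapprox Z^{1/2}O_K\theta+\min\{Z^{1/2},Z/K\}.$$
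For $K\ge2$, the operator $P_K\partial_i$ is $K$ times convolution with a rescaled annular kernel. Thus (9) and (23) give
$$\begin{aligned}|\langle\operatorname{div}\Phi_j\rangle|&\lessapprox\|\Phi_j\|_\infty+\sum_{K\ge2}K^{1-\alpha/2}\|O_K\Phi_j\|_*\\&\lessapprox Z^{1/2}+Z^{1/\alpha-1/2}+Z^{1-\alpha/4}\lesssim Z^{1-\delta}.\end{aligned}$$
The last inequality holds precisely because $\alpha>2/3$.

Next, use (10) with $g=1$, together with (18), (22) and $\gamma>\alpha/2$:
$$|\langle[\Lambda^\alpha,\rho^jm]\cdot\omega\rangle|\lessapprox1+\sum_KK^{\alpha/2-\gamma}\|W\|_{C^\gamma}\lessapprox Z^{1-\delta}.$$
The third term on the right of (16) is $\lessapprox Z^{1/2}$ pointwise.

Finally, $\|\nabla(\rho^j\zeta)\|_\infty\lesssim Q$, so convolution with $\phi^M$ changes $\rho^j\zeta$ by $O(1)$. Apply (7) to (16) and take the supremum over $(t_0,x_0)$:
$$\|\zeta\|_\infty\lessapprox Z^{1-\delta},\qquad \|\rho\zeta\|_\infty\lessapprox Z^{1-\delta}+\|\zeta\|_\infty\|v\|_\infty. \tag{24}$$

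**Step 5. Closing the estimate.** By (13),
$$|\operatorname{div}V|+|\operatorname{curl}V|\lesssim|\zeta|+|\eta|+|V|.$$
So (12) and (24) give $Z\lessapprox Z^{1-\delta}$, and hence $Z\lessapprox1$.

Now apply (12) to $v$. By (13), (24) and consequence 2,
$$\|\nabla v\|_\infty\lessapprox1+\|v\|_\infty\lesssim1+\|\nabla v\|_\infty^{1/2}.$$
Thus $\|v\|_\infty+\|\nabla v\|_\infty\lessapprox1$. Since $u=v+\theta e$, estimate (22) gives
$$\|u\|_{C^{1/2}}\lessapprox1. \tag{25}$$

It remains to bound $Q$ by a power of this norm. Use the bilinear formula (2) with $b=f=u$. Split $u=u'+u''$, where $u'=P_{\le K/16}u$ for $K\ge16$ and $u'=0$ otherwise. The $(u',u')$ term vanishes by Fourier support. Hence
$$\|[P_K,u\cdot\nabla]u\|_{L^2}\lesssim K^{1/2}\|u\|_{C^{1/2}}\|u''\|_{L^2}.$$
Summing the energy identities for the blocks $u_K$ with weights $K^{12}$, we get
$$\frac d{dt}\sum_KK^{12}\|u_K\|_{L^2}^2+c\|u\|_{H^{6+\alpha/2}}^2\le C+C\|u\|_{C^{1/2}}\|u\|_{H^{6+1/4}}^2.$$
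Since $1/4<\alpha/2$, we may interpolate $H^{6+1/4}$ between $L^2$ and $H^{6+\alpha/2}$ and apply Young's inequality. This gives $Q\lesssim(1+\|u\|_{C^{1/2}})^C$. By (25), $Q\lessapprox1$, which proves Theorem 1. ∎

## 4. Proof of Theorem 2

The local $H^\sigma$ solution lies in every $H^k$ at positive times, because $\alpha,\beta>0$. So we may assume that the data lie in every $H^k$. The maximum principle and the energy identities give
$$\|\theta\|_\infty+\|(u,\theta)\|_{L^\infty_tL^2}+\int_0^T\!\!\int\Gamma_\beta\theta\,dx\,dt\lesssim1.$$

Use Section 2 with $b=u$, and put $S=1+\|\nabla u\|_\infty\lesssim Q$. By Lemma 4,
$$\|\theta_L\|_\infty\lesssim SL^{-\beta},\qquad \|\nabla\theta\|_\infty\lesssim S^{1/\beta}. \tag{26}$$
The standard $H^6$ energy inequality therefore reads
$$\frac d{dt}\|(u,\theta)\|_{H^6}^2+c\|(u,\theta)\|_{H^{6+\min\{\alpha,\beta\}/2}}^2\le CS^{1/\beta}\|(u,\theta)\|_{H^6}^2.$$
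Interpolation with $L^2$ gives $Q\lesssim S^C$. In view of (12), it suffices to prove that, for some $\delta=\delta(\alpha,\beta)>0$,
$$\|\omega\|_\infty\lessapprox S^{1-\delta}. \tag{27}$$

Put
$$\tau=\tfrac{\alpha+\beta}2>\tfrac12,\qquad a=\tfrac{|\alpha-\beta|}2<\tfrac12,\qquad \mathcal M=\nu\Lambda^\alpha-\kappa\Lambda^\beta.$$
The operator $\mathcal M$ has order at most $\tau+a$, and $P_1\mathcal M$ has an integrable kernel. The equations give
$$\mathcal L\omega=\partial_1\theta,\qquad \mathcal L(\theta^2)+\kappa\Gamma_\beta\theta=\mathcal M(\theta^2). \tag{28}$$

Choose the scales as follows.

- If $\beta>\alpha$, take $N^\beta$ comparable to $S$, and $M=Q$.
- If $\alpha\ge\beta$, fix $\varepsilon>0$ with $(1+\varepsilon)(1-\beta)<\alpha$. Take $N^\alpha$ comparable to $C_1S^{1+\varepsilon}$ with $C_1$ large, and $M=N$.

Let $E=\langle\Gamma_\beta\theta\rangle$ and $B=E^{1/2}+N^a$.

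**Claim.** *For $f\in\{\theta,\theta^2\}$, annular $\psi$, and $K\ge2$,*
$$|\langle\psi^K*f\rangle|\lessapprox K^{-\tau}\min\{1,N/K\}^{1/2}B. \tag{29}$$

We have $O_Kf\lesssim O_K\theta$, so for $K\le N$ the claim follows from (9) and Lemma 3(a). Let $K>N$.

*Case $\beta>\alpha$.* For $L>N$, put $E_L=\langle\Gamma_\beta\theta_L\rangle$. By (2) and (3),
$$\mathcal L(\theta_L^2)+\tfrac\kappa2\Gamma_\beta\theta_L\le CS^2L^{-2\beta}\,\Gamma_\beta\theta+\mathcal M(\theta_L^2).$$
Only the blocks $K'\le8L$ of $\theta_L^2$ can be nonzero, and $\|O_{K'}(\theta_L^2)\|_*\lesssim\|\theta_L\|_\infty(K')^{-\beta/2}E_L^{1/2}$. So (9) gives
$$|\langle\mathcal M(\theta_L^2)\rangle|\lessapprox\|\theta_L\|_\infty^2+L^a\|\theta_L\|_\infty E_L^{1/2}.$$
By (7), (26) and Young's inequality,
$$E_L^{1/2}\lessapprox(N/L)^\beta(E^{1/2}+L^a)\le(N/L)^\tau B.$$
Both $\tau$ and $1-\beta/2$ exceed $1/2$. So Lemma 3(c) gives $\|O_K\theta\|_*\lessapprox K^{-\beta/2}(N/K)^{1/2}B$, and (9) proves (29).

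*Case $\alpha\ge\beta$.* Here we gain regularity on $p$. Put
$$w=1+p,\qquad \ell=\log w,\qquad z=\nabla\ell,\qquad J(t)=\int w|z|^2\,dx.$$
We have $0\le\ell\lesssim\log Q$, and $J(t_0)\lesssim N^2$ by the choice of $\phi$. The inequality $1-e^{-s}\ge s/(1+s)$ for $s\ge0$ gives
$$\sqrt{w(x)}\,|\ell(x)-\ell(y)|\lessapprox\big|\sqrt{w(x)}-\sqrt{w(y)}\big|\le\big|\sqrt{p(x)}-\sqrt{p(y)}\big|.$$
By (8), it follows that $\int_0^{t_0}\!\int w\,\Gamma_\alpha\ell\lessapprox1$.

Next, $J'=\int(2z\cdot\nabla\partial_tw-|z|^2\partial_tw)$. Self-adjointness of $\Lambda^\alpha$ gives
$$\int\big(2z\cdot\Lambda^\alpha(wz)-|z|^2\Lambda^\alpha w\big)=\int w\,\Gamma_\alpha z.$$
The adjoint equation therefore yields
$$-J'+\nu\int w\,\Gamma_\alpha z=2\sum_{i,j}\int w\,z_iz_j\,\partial_iu_j\le2SJ.$$
By Lemma 3(a) and (b), $\int w\,\Gamma_\alpha z\ge cN^\alpha J-CN^2\int w\,\Gamma_\alpha\ell$. For $C_1$ large the term $2SJ$ is absorbed. Integrating in time gives
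$$\int_0^{t_0}J\,dt\lessapprox N^{2-\alpha}.$$

Now write $\psi$ as the divergence of an annular vector kernel, and integrate by parts. Using (1) and $\nabla p=wz$,
$$|\langle\psi^K*f\rangle|\lesssim K^{-1-\beta/2}\Big(\int_0^{t_0}J\Big)^{1/2}\Big(\int_0^{t_0}\!\!\int w\,\Gamma_\beta\theta\Big)^{1/2}\lessapprox K^{-\tau}(N/K)^{1-\alpha/2}B.$$
This proves the claim.

**Conclusion.** Apply (7) to the second equation in (28), and sum (29) over $K$:
$$E\lessapprox1+B\sum_KK^a\min\{1,N/K\}^{1/2}\lessapprox N^aB.$$
Hence $B\lessapprox N^a$. Since $0<1-\tau<1/2$, the first equation in (28) now gives
$$\|\phi^M*\omega\|_\infty\lessapprox1+N^a\sum_KK^{1-\tau}\min\{1,N/K\}^{1/2}\lesssim N^{1-\min\{\alpha,\beta\}}. \tag{30}$$

If $\beta>\alpha$, then $M=Q$ and $\|\omega-\phi^M*\omega\|_\infty\lesssim1$. So $\|\omega\|_\infty\lessapprox S^{(1-\alpha)/\beta}$, which is (27).

If $\alpha\ge\beta$, the right side of (30) is $\lesssim S^{1-\delta}$ by the choice of $\varepsilon$. By (4) and (26),
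$$\|\omega_L\|_\infty\lesssim S^2L^{-\alpha}+SL^{1-\alpha-\beta}.$$
Consequently,
$$\|\omega-\phi^N*\omega\|_\infty\lesssim\sum_L\min\{1,L/N\}\,\|\omega_L\|_\infty\lesssim S^2N^{-\alpha}+SN^{1-\alpha-\beta}\lesssim S^{1-\delta}.$$
This proves (27), and with it Theorem 2. ∎
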